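# Gromov's embedding problem for Alexandrov spaces is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked which finite metric spaces embed isometrically into spaces of nonnegative, or nonpositive, curvature in the sense of Alexandrov. The answer is known for at most five points. We prove that both problems are algorithmically undecidable, even for a fixed number of points, and that the embeddable metrics do not form a semialgebraic set. We also determine which compact convex sets are rational affine sections of the cones of embeddable squared metrics: exactly those defined by a recursively enumerable system of linear inequalities.

## 1. Introduction

By a CBB(0) or CAT(0) space we mean a complete geodesic space satisfying the global Alexandrov comparison for curvature $\ge0$ or $\le 0$. The dimension may be infinite. Among complete geodesic spaces, these classes are characterized respectively by

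$$|px|^2+|py|^2+|pz|^2\ \ge\ \tfrac13\big(|xy|^2+|yz|^2+|zx|^2\big),\tag{$1^+$}$$

$$|px|^2+|xy|^2+|yz|^2+|zp|^2\ \ge\ |py|^2+|xz|^2.\tag{$1^-$}$$

The first characterization is due to Lebedeva and Petrunin [LP10], and the second to Berg and Nikolaev [BN]. Lebedeva and Petrunin asked whether, given a four-point condition on a length space, one can work out which four-point subspaces actually occur. For the conditions $(1^\pm)$ and $n$-point subspaces, this is Gromov's problem ([G99, §1.19$_+$], [G01, §15]; see also [ANN, §1.4]):

> Which finite metric spaces embed isometrically into a CBB(0) space? Which embed into a CAT(0) space?

Let $\mathcal C_n^+\subset\mathbb R^{\binom n2}$ be the set of arrays $(|x_ix_j|^2)$, where $x_1,\dots,x_n$ are points of a CBB(0) space, not necessarily distinct. Define $\mathcal C_n^-$ in the same way for CAT(0) spaces.

### Previous results

The sets $\mathcal C_n^\pm$ are closed convex cones, so they are cut out by linear inequalities in the squared distances (Andoni, Naor and Neiman [ANN]). Explicit descriptions are known only for $n\le5$.

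- The case $n=4$ goes back to Wald [W] and Gromov [G01].
- Toyoda [T20] described $\mathcal C_5^-$. Another proof is in [LP21].
- Lebedeva and Petrunin [LP22] described $\mathcal C_5^+$, and showed that Riemannian manifolds give the same answer.

For $n=6$ there are further necessary conditions and proposed answers [LPZ, LP21, T24]. For a fixed number of points, the known answers and the proposed six-point answers are semialgebraic.

### New results

Each theorem holds for both signs.

**Theorem 1 (undecidability).** *There is an $n$ such that no algorithm decides whether a metric space with at most $n$ points and integer squared distances embeds isometrically into a CBB(0) space. The same holds for CAT(0) spaces. Both problems are $\Pi^0_1$-complete, that is, equivalent to the complement of the halting problem.*

**Theorem 2 (no semialgebraic description).** *For $n\ge2072$, the cone $\mathcal C_n^\pm$ is not semialgebraic. It is not definable in any o-minimal expansion of the real field. The same holds for the set $\mathcal R_n\subset \mathcal C_n^+$ of arrays coming from complete Riemannian manifolds of nonnegative sectional curvature.*

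In particular, these sets cannot be described by finitely many graph comparisons in the sense of [LPZ], or by finitely many semialgebraic families of inequalities.

**Theorem 3 (universality).** *For a compact convex set $K\subset\mathbb R^m$, the following are equivalent.*

1. *$K$ is the solution set of a recursively enumerable system of affine inequalities with integer coefficients.*
2. *$K=D^{-1}(\mathcal C_n^\pm)$ for some $n$ and some affine map $D:\mathbb R^m\to\mathbb R^{\binom n2}$ with rational coefficients.*

*Moreover, $n$ can be chosen to depend only on $m$.*

Thus Gromov's problem has no algorithmic solution. The particular case $n=6$ is not settled here.

All three theorems follow from the next one. Write $\mathbb N=\{0,1,2,\dots\}$, and let $\|f\|_1$ be the sum of the absolute values of the coefficients of a polynomial $f$.

**Theorem 4.** *Let $\mathcal P$ be the space of real polynomials in $k\geq1$ variables of degree at most some fixed bound, and put $\theta=1/(4k+4)$. There are an integer $n$ and affine maps $D^\pm:\mathcal P\to\mathbb R^{\binom n2}$ with rational coefficients such that:*

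*(a) if $D^\pm(f)\in\mathcal C_n^\pm$, then $f\ge0$ on $\mathbb N^k$;*

*(b) if $f\ge0$ on $\mathbb N^k$ and $\|f\|_1\le\theta$, then $D^\pm(f)\in\mathcal C_n^\pm$.*

### Outline

Finitely many distances can force a space to contain a cyclic arrangement of flat polytopes. The squared distance to one further point gives a convex function on each polytope. Convexity propagates an inequality around the cycles indefinitely, and this tests $f$ at every point of $\mathbb N^k$. This proves (a). For (b), we construct a suitable linear functional on a covering of the arrangement and build the required spaces from it.

Encoding polynomials by commuting matrices is standard in automata theory; see, for example, [B]. Quotients of Hilbert and Euclidean spaces were used in the study of Gromov's problem in [LPZ, Z].

## 2. Flat polytopes

We use the following known facts.

**(F1)** A length space satisfying $(1^+)$, respectively $(1^-)$, embeds isometrically into a CBB(0), respectively CAT(0), space. To see this, apply [LP10] or [BN] to its ultrapower.

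**(F2)** Let $\iota:F\to Y$ be an isometric embedding of a convex Euclidean set, and let $q\in Y$. The function $x\mapsto|q\,\iota(x)|^2-|x|^2$ is concave if $Y$ is CBB(0), and convex if $Y$ is CAT(0). This is the point-on-side comparison.

**(F3)** (Lang–Schroeder [LS], Sturm [S].) Put $(y|y')_p=\frac12(|py|^2+|py'|^2-|yy'|^2)$. In a CBB(0) space, $\sum_{i,j}\lambda_i\lambda_j(y_i|y_j)_p\ge0$ whenever all $\lambda_i\ge0$.

**(F4)** (Reshetnyak [BH, II.11.1].) Gluing two CAT(0) spaces along isometric closed convex subsets gives a CAT(0) space, in which both embed isometrically.

We also use an elementary observation.

**(F5)** A convex function on a polytope that vanishes at the vertices and at one relative interior point vanishes identically.

The next lemma is a form of known rigidity results (compare [LS, Y] and [BH, II.2]). We include a proof.

**Lemma 5.** *Let $F=\operatorname{conv}(a_1,\dots,a_N)$ be a Euclidean polytope. Fix $0<\eta<1$ and put*

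$$c_1=a_1,\qquad c_j=(1-\eta)c_{j-1}+\eta a_j.\tag{2}$$

*Let $A\subset F$ be a finite set containing all the $a_j$ and $c_j$, and let $Y$ be CBB(0) or CAT(0).*

*(i) Every isometric embedding $\iota:A\to Y$ extends to an isometric embedding of $F$.*

*(ii) Two isometric embeddings of a polytope into $Y$ coincide if they agree at the vertices and at one relative interior point.*

*Proof.* A *move* replaces a relative interior point $y$ of a polytope by $(1-t)y+ta$, where $a$ is a vertex and $0\le t<1$. Every relative interior point is a convex combination of $y$ and the vertices, with positive weight on $y$. So it can be reached from $y$ in finitely many moves.

*(ii)* The geodesic from the image of a relative interior point $y$ to the image of a vertex is unique. In a CAT(0) space all geodesics are unique. In a CBB(0) space, this one extends past the image of $y$, and geodesics do not branch. Hence moves preserve agreement of the two embeddings, and (ii) follows by continuity.

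*(i), CBB(0) case.* Let $y\in A$ be a relative interior point of $F$, such as $c_N$. Let $x=(1-t)y+ta$ be obtained by a move. Put $p=\iota(y)$, and let $z$ be the point at parameter $t$ on a geodesic from $p$ to $\iota(a)$. By (F2), $|z\,\iota(w)|\ge|x-w|$ for all $w\in A$. Equivalently,

$$(z|\iota w)_p\le\langle x-y,w-y\rangle.\tag{3}$$

Write $y=\sum_{w\in A}\lambda_ww$ as a convex combination with all $\lambda_w>0$. Apply (F3) with weights $\lambda_w$ on $\iota(w)$ and $\varepsilon$ on $z$. The term independent of $\varepsilon$ is $|\sum\lambda_w(w-y)|^2=0$. Letting $\varepsilon\to0$ gives $\sum\lambda_w(z|\iota w)_p\ge0$.

The right sides of (3) have weighted sum zero, so every inequality (3) is an equality. Thus $x\mapsto z$ extends $\iota$ isometrically to $A\cup\{x\}$. Repeating this, we extend $\iota$ to a countable dense subset of $F$, and then to $F$ by completeness.

*(i), CAT(0) case.* Put $F_j=\operatorname{conv}(a_1,\dots,a_j)$. We construct inductively isometric embeddings $\iota_j:F_j\to Y$ that agree with $\iota$ at $a_1,\dots,a_j,c_j$. The case $j=1$ is trivial. Since $c_j$ is a relative interior point of $F_j$, (F2) and (F5) give

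$$|\iota(w)\,\iota_j(x)|=|w-x|\qquad(w\in A,\ x\in F_j).\tag{4}$$

Take $w=a_{j+1}$ and $x,x'\in F_j$. By (4) and the first variation formula, the triangle $\iota(w),\iota_j(x),\iota_j(x')$ is degenerate or has its comparison angle at $\iota_j(x)$. It is therefore flat [BH, II.2.9].

Send $(1-t)x+tw$ to the point at parameter $t$ on the geodesic from $\iota_j(x)$ to $\iota(w)$. By flatness this rule preserves distances, so it defines an isometric embedding $\iota_{j+1}$. It agrees with $\iota$ at $c_{j+1}$ by uniqueness of geodesics. Finally, (4) with $j=N$ shows that $\iota_N$ extends $\iota$. ∎

## 3. The encoding

Fix $\mathcal P$. All constants below depend only on $\mathcal P$. Call $f\in\mathcal P$ *admissible* if $f\ge0$ on $\mathbb N^k$ and $\|f\|_1\le\theta$.

### 3.1. A labelled graph

Identify $V=\mathcal P^*$ with $\mathbb R^d$ using the basis dual to the monomials, and put $I=[-1,1]^d$. For $\mathbf j\in\mathbb N^k$, let $v_{\mathbf j}\in V$ be evaluation at $\mathbf j$. Note that $v_0\in I$. The adjoints of the unit shifts of the variables are integer matrices $M_1,\dots,M_k$ with $M_iv_{\mathbf j}=v_{\mathbf j+\mathbf e_i}$.

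Associate to $f$ the linear functional $u(w)=-w(f)$ on $V$. Then

$$u(v_{\mathbf j})=-f(\mathbf j),\qquad |u|\le\|f\|_1\ \text{ on }I.$$

Let $\Gamma$ be the graph consisting of $k$ directed cycles of length $30$ that share one vertex $b$. Label the first edge $e$ of the $i$th cycle by $A_e=\kappa M_i$, and every other edge by $A_e=\kappa\,\mathrm{Id}$. Here $\kappa>0$ is rational and so small that $A_eI\subset\theta^2I$ for all $e$.

Applying the labels along a directed walk from $b$ to $b$ takes $v_0$ to a positive multiple of some $v_{\mathbf j}$. Every $\mathbf j\in\mathbb N^k$ arises in this way.

### 3.2. Cells

Let $U=\mathbb R\times\mathbb R\times V$, with coordinates $(t,z,w)$ and inner product $tt'+(zz'+w\cdot w')/(9+d)$. Consider the prism

$$\Pi=\{1\}\times[-1,3]\times I.$$

Inner products of points of $\Pi$ lie in $[0,2]$.

For a graph $\Delta$ covering $\Gamma$, let $H(\Delta)$ be the Hilbert space of square-summable families $h_\tau=(t_\tau,z_\tau,w_\tau)\in U$ indexed by its vertices, with norm

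$$\|h\|^2=\sum_\tau|h_\tau|^2+\sum_{\text{edges }\sigma\tau}(t_\sigma+t_\tau)^2.$$

Put $E=H(\Gamma)$. Write $[z,w]_\tau$ for the element equal to $(1,z,w)$ at $\tau$ and to zero elsewhere. Write $\Pi_\tau$ for the copy of $\Pi$ at $\tau$.

For an edge $e:\sigma\to\tau$, define an affine map $s_e:I\to E$ by

$$[0,A_ew]_\tau=\theta\,[0,w]_\sigma+(1-\theta)\,s_e(w).\tag{5}$$

The *cell* of $e$ is the polytope

$$F_e=\operatorname{conv}\big(\Pi_\sigma\cup\Pi_\tau\cup s_e(I)\big).$$

Its points are supported in $\{\sigma,\tau\}$ and satisfy $t_\sigma+t_\tau=1$.

Inner products of points of $\Pi_\sigma\cup\Pi_\tau$ lie in $[1,2k+2]$. Each $s_e(w)$ is a positive multiple of $p-\theta p'$ for two such points $p,p'$. Since $1-2\theta(2k+2)=0$, it follows that

$$\langle x,y\rangle\ge0\qquad(x,y\in F_e).\tag{6}$$

### 3.3. A functional on a covering

For each vertex $\rho$ of $\Gamma$ and each sign, take a copy $T_{\rho,\pm}$ of the universal covering tree of $\Gamma$, rooted at a vertex over $\rho$. Let $T$ be the disjoint union of these trees. Its edges inherit directions and labels.

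Let $G$ be the product of $\pi_1(\Gamma)$ with a finite cyclic group permuting the copies simply transitively. Then $G$ acts simply transitively on the lifts of each vertex and of each edge of $\Gamma$. It acts orthogonally on $H(T)$.

If $x\in F_e$, then each lift of $e$ gives a *lift* $\tilde x\in H(T)$ by copying coordinates. Lifting to a fixed edge preserves inner products. The group $G$ acts simply transitively on the lifts of $x$.

For a vertex $\sigma$ of $T_{\rho,\pm}$, let $|\sigma|$ be its distance to the root. Put $u_b=u$, and $u_\rho=0$ for $\rho\ne b$. Define a linear functional $\ell_\sigma$ on $U$ by the following rules.

- **(R1)** If $\sigma$ is the root, $\ell_\sigma=\pm z+u_\rho(w)$.
- **(R2)** If the path from $\sigma$ to the root consists of edges $e_1,\dots,e_j$, with $j\ge1$, all directed toward the root, then $\ell_\sigma=\theta^{-j}u_\rho(A_{e_j}\cdots A_{e_1}w)$.
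- **(R3)** If the edge between $\sigma$ and its parent is directed toward $\sigma$, then $\ell_\sigma=-\theta^{|\sigma|}t$.
- **(R4)** Otherwise, $\ell_\sigma=0$.

Put $\ell(h)=\sum_\sigma\ell_\sigma(h_\sigma)$. For finitely supported $h$, this is an affine function of $f$.

Suppose $\|f\|_1\le\theta$. Then

$$|\ell_\sigma|\le\theta^{|\sigma|}\tag{7}$$

on $\Pi$ if $\sigma$ is not a root, and on $\Pi\cap\{z=0\}$ if it is. Each tree has at most $(2k)^j$ vertices at depth $j$, and $2k\theta^2<1$. Since $\Pi$ spans $U$, there is an integer $B\geq1$, independent of $f$, with $\sum_\sigma|\ell_\sigma|^2\le B^2$ in the dual norm of $U$. So $\ell$ is a bounded functional with $\|\ell\|\le B$. We identify it with a vector of $H(T)$.

### 3.4. Marked points

Let $S\subset E$ consist of the following rational points.

- **Type I.** For each vertex $\tau$: the points $[1,0]_\tau$ and $[2,0]_\tau$, and the vertices of $\Pi_\tau$.
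- **Type II.** The point $[0,v_0]_b$, and the points $s_e(w)$ for each edge $e$ and each vertex $w$ of $I$.
- **Type III.** For each edge $e:\sigma\to\tau$, list as $a_1,\dots,a_N$ the type I points at $\sigma$ and $\tau$ and the type II points $s_e(w)$, starting with $a_1=[1,0]_\tau$. Take the points $c_j$ given by (2). Here $\eta$ is rational and so small that $\|c_j-a_1\|\le\theta/B$ for all $j$.

Suppose $\|f\|_1\le\theta$. A type I point $[z,w]_\rho$ has a lift at the root of $T_{\rho,\operatorname{sign}z}$. There $\ell$ takes the value $|z|+u_\rho(w)\ge1-\theta$. On every other lift, $\ell\le\theta$ by (R1) and (7). Passing from $a_1$ to a type III point $c_j$ changes the values on corresponding lifts by at most $\theta$.

Since $\theta\le1/8$, each point $x$ of type I or III therefore has a *distinguished lift* $x^*$, independent of $f$, such that

$$\ell(x^*)\ge\tfrac34,\qquad \ell(\tilde x)\le\tfrac14\quad\text{for every other lift }\tilde x.\tag{8}$$

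For arbitrary $f\in\mathcal P$, define

$$\varphi_f(x)=\begin{cases}\ell(x^*)&\text{if $x$ has type I or III},\\0&\text{if $x$ has type II}.\end{cases}$$

This is affine in $f$, with rational coefficients. The two cases do not overlap: the next proof, applied to $f=0$, shows that $\ell\le0$ on all lifts of type II points.

**Lemma 6.** *If $f$ is admissible and $x\in S$, then $\varphi_f(x)=\sup\ell(\tilde x)$, where the supremum is over all lifts of $x$.*

*Proof.* For types I and III this is (8). By square summability, the supremum is always at least zero. It remains to show that $\ell\le0$ on every lift of a type II point.

For the points $s_e(w)$, by (5) we need

$$\ell_\tau(1,0,A_ew)\le\theta\,\ell_\sigma(1,0,w)$$

for each edge $e:\sigma\to\tau$ of $T$. There are three cases.

- If $\sigma$ is the parent of $\tau$, the left side is $-\theta^{|\sigma|+1}$, and (7) applies.
- If $\tau$ is the parent and falls under (R1) or (R2), then $\sigma$ falls under (R2), and equality holds.
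- If $\tau$ is the parent and falls under (R3) or (R4), then the left side is nonpositive and $\ell_\sigma=0$.

Now consider a lift of $[0,v_0]_b$. Under (R3) or (R4), the value of $\ell$ is nonpositive. Under (R1) or (R2), it is zero or a positive multiple of $u(v_{\mathbf j})=-f(\mathbf j)\le0$. ∎

### 3.5. Embeddability implies positivity

Our arrays will be indexed by $S\cup\{q\}$, where $q$ is one additional point. Put $n=|S|+1$.

**Lemma 7.** *Let $f\in\mathcal P$, let $Q$ be a positive definite quadratic form on $E$, and let $\gamma>0$ and $\gamma_0\in\mathbb R$. Suppose that $D\in\mathcal C_n^\pm$ satisfies*

$$D(x,y)=Q(x-y)\quad\text{for $x,y\in S$ in a common cell},$$

$$D(q,x)=Q(x)+\gamma_0\mp\gamma\,\varphi_f(x)\quad\text{for }x\in S.$$

*Then $f\ge0$ on $\mathbb N^k$.*

*Proof.* Realize $D$ in a space $Y$ of the corresponding class. By Lemma 5(i), the embedding of $S\cap F_e$ extends to an isometric embedding $\iota_e:(F_e,Q)\to Y$. By Lemma 5(ii), the maps $\iota_e$ for the edges at $\tau$ agree on $\Pi_\tau$. By (F2), the functions

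$$\psi_e(x)=\mp\gamma^{-1}\big(|q\,\iota_e(x)|^2-Q(x)-\gamma_0\big)$$

are convex. They equal $\varphi_f$ at marked points and agree on the prisms. Write $\psi$ for their common value on the prisms.

On $\Pi_b$, the convex function $\psi([z,w]_b)-z-u(w)$ vanishes at the vertices of the pyramid with base $\{3\}\times I$ and apex $(1,0)$. It also vanishes at the interior point $(2,0)$. By (F5) it vanishes on the whole pyramid. A convex function that vanishes on an open set is nonnegative, so

$$u(w)\le\psi([0,w]_b)\qquad(w\in I).\tag{9}$$

Next, $\psi_e\le0$ on $s_e(I)$, because $\varphi_f$ vanishes at type II points. For $e:\sigma\to\tau$, convexity and (5) give

$$\psi([0,A_ew]_\tau)\le\theta\,\psi([0,w]_\sigma)\qquad(w\in I).$$

Start from $\psi([0,v_0]_b)=0$ and apply this inequality along directed walks. For every $\mathbf j$ we obtain $\psi([0,w]_b)\le0$ for some positive multiple $w\in I$ of $v_{\mathbf j}$. By (9), $f(\mathbf j)\ge0$. ∎

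## 4. Theorem 4 for nonnegative curvature

For $x,y\in S$, define

$$D^+(f)(x,y)=\|x\|^2+\|y\|^2-2\max\langle\tilde x,\tilde y\rangle,$$

$$D^+(f)(q,x)=\|x\|^2+B^2-2\varphi_f(x).$$

The maximum is over all lifts. It is attained and rational: we may fix $\tilde x$, and then all but finitely many $\tilde y$ give zero. Thus $D^+$ is a rational affine map.

Let $x,y\in F_e$. Their lifts to the same lift of $e$ have inner product $\langle x,y\rangle$. Their lifts to different lifts of $e$ are orthogonal, since those edges have no equal or adjacent vertices. By (6), $D^+(f)(x,y)=\|x-y\|^2$. Lemma 7 now gives (a).

For (b), let $f$ be admissible. Put $\mathcal H=H(T)\oplus\mathbb R$, with $G$ acting trivially on the second summand. Let $\mathcal H/G$ be the metric space associated with the pseudometric $\inf_g\|h-gh'\|$. It is a length space.

It also satisfies $(1^+)$. Indeed, fix a representative of $p$, and choose representatives of $x,y,z$ that almost realize their distances to $p$. Their mutual distances are at least the quotient distances, and $(1^+)$ holds in $\mathcal H$. By (F1), $\mathcal H/G$ embeds into a CBB(0) space.

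Send $x\in S$ to the orbit of its lifts. Send $q$ to the orbit of $\big(\ell,\sqrt{B^2-\|\ell\|^2}\big)$. By Lemma 6, the squared distances are exactly $D^+(f)$. ∎

## 5. Theorem 4 for nonpositive curvature

Quotients do not preserve the CAT(0) condition, so this case takes three steps. We first realize $\varphi_f$ in a CAT(0) space with a $G$-action. We then remove the action by gluing. The gluing leaves some distances unknown, and the last step corrects them.

Identify the index $q$ with $0\in E$. Call a pair in $S\cup\{q\}$ *near* if the union of its supports is contained in an edge of $\Gamma$, and *far* otherwise. Pairs in a common cell are near, as are all pairs containing $q$.

In Steps 1 and 2, $f$ is admissible.

### Step 1. An equivariant realization

Consider the unit vector

$$\nu=\Big(\frac{\ell}{2B},\sqrt{1-\frac{\|\ell\|^2}{4B^2}}\Big)\in\mathcal H$$

and the closed convex $G$-invariant cone

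$$C=\{h\in\mathcal H:\langle h,g\nu\rangle\le0\text{ for all }g\in G\}.$$

Since $\|\ell\|\le B$, we have $\langle\nu,g\nu\rangle\ge1/2$ for all $g$. We claim that

$$\operatorname{dist}(\tilde x,C)=\frac{\varphi_f(x)}{2B}\qquad(x\in S).\tag{10}$$

Lifts of type II points lie in $C$ by Lemma 6. For the other points, it suffices to consider $x^*$. Put $\delta=\langle x^*,\nu\rangle=\varphi_f(x)/(2B)$. The distance from $x^*$ to $C$ is at least $\delta$. For $g\ne1$, (8) gives

$$\langle x^*,g\nu\rangle\le\delta/2\le\delta\langle\nu,g\nu\rangle.$$

Hence $x^*-\delta\nu\in C$, which proves (10).

Let $Z$ be obtained by gluing $C\times[0,\infty)$ to $\mathcal H$ along $C\times\{0\}=C$. By (F4), $Z$ is CAT(0). The group $G$ acts on $Z$ and fixes the point $o=(0,1)\in C\times[0,\infty)$. For $h\in\mathcal H$,

$$|oh|^2=\|h\|^2+1+2\operatorname{dist}(h,C).\tag{11}$$

To prove this, let $h'$ be the nearest point of $C$ to $h$, and put $\delta=\|h-h'\|$. Then $h'\perp h-h'$, and $\|c-h\|^2\ge\|c-h'\|^2+\delta^2$ for $c\in C$. Therefore

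$$|oh|=\inf_{c\in C}\Big(\sqrt{1+\|c\|^2}+\|c-h\|\Big)\ge\sqrt{(1+\delta)^2+\|h'\|^2}.$$

The value on the right is attained at $c=h'/(1+\delta)$. This gives (11).

### Step 2. Removing the group action

Fix an integer $R\ge1+\max_{x\in S}\|x\|$. Define a rational positive definite form on $E$ by

$$Q_1(h)=\|h\|^2+R^2\sum_\tau t_\tau^2.$$

For any $f\in\mathcal P$, let $D_1(f)$ be the array that vanishes on far pairs and is given on near pairs by

$$D_1(f)(x,y)=Q_1(x-y),\qquad D_1(f)(q,x)=Q_1(x)+1+\varphi_f(x)/B\qquad(x,y\in S).$$

**Lemma 8.** *There is a constant $M$ with the following property. For every admissible $f$ there is an array $J$, supported on far pairs and with entries in $[0,M]$, such that $D_1(f)+J\in\mathcal C_n^-$.*

*Proof.* The set

$$W=\{(y,r)\in Z\times\mathbb R:|oy|\le r\}$$

is closed and convex. Choose a lift $\tilde\tau\in T$ of each vertex $\tau$ of $\Gamma$. For $e:\sigma\to\tau$, let $\tilde e$ be the lift starting at $\tilde\sigma$. It ends at $g_e\tilde\tau$ for some $g_e\in G$.

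For each edge $e$ take a *piece* $Y_e=Z\times\mathbb R^2$. It contains two closed convex copies of $W$, called its *gates*:

$$(y,r)\mapsto(y,r,0)\ \text{ at }\sigma,\qquad (y,r)\mapsto(g_ey,0,r)\ \text{ at }\tau.$$

They meet only at $(o,0,0)$. At each vertex of $\Gamma$, identify the gates of the incident pieces using these parametrizations. Let $Y$ be the resulting length space: distances are infima of lengths of chains in which consecutive points lie in a common piece. The points $(o,0,0)$ become one point $q$. The distance $|qy|$ measured within a piece is compatible with the identifications.

*Crossing a piece takes angle at least $\pi/3$.* Let $p=(y,r,0)$ and $p'=(y',0,r')$ lie in the two gates of one piece, with $p,p'\ne q$. Put $a=|oy|$ and $a'=|oy'|$. Then $|qp|\ge\sqrt2\,a$ and $|qp'|\ge\sqrt2\,a'$, so

$$|pp'|^2\ge(a-a')^2+r^2+r'^2\ge|qp|^2+|qp'|^2-|qp|\,|qp'|.$$

Thus the comparison angle of $p,p'$ at $q$ is at least $\pi/3$.

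It follows that a chain from $y$ to $y'$ has length at least $|qy|+|qy'|$ if it passes through $q$ or makes three such crossings. The first case is immediate. In the second, lay the comparison triangles of its steps side by side around the origin of the plane. Their total angle is at least $\pi$. The developed chain therefore meets the ray opposite to its starting point, which gives the bound.

*Every quadruple in $Y$ embeds in a CAT(0) space.* Take four points, lying in the pieces of edges $e_1,\dots,e_4$. Call an edge *relevant* if it has an endpoint within distance $2$ of an endpoint of some $e_i$. Each of the $k$ cycles contains at most $4\cdot7<30$ relevant edges. Deleting one irrelevant edge from each cycle leaves a tree. Let $Y'$ be obtained by gluing only the pieces over this tree. By repeated use of (F4), $Y'$ is CAT(0) and contains its pieces isometrically.

Consider a chain in $Y$ between two of the four points, say $y$ and $y'$. Merge consecutive steps that lie in the same piece. If the chain uses only relevant pieces, it is a chain in $Y'$. Otherwise it passes through $q$ or makes at least three crossings. Its length is then at least $|qy|+|qy'|\ge|yy'|_{Y'}$. Since every chain in $Y'$ is a chain in $Y$, the four points have the same distances in both spaces.

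Consequently $Y$ satisfies $(1^-)$, and every piece embeds isometrically in $Y$. By (F1), $Y$ embeds into a CAT(0) space.

*Placing the marked points.* Send a point $x\in S$ supported in $e:\sigma\to\tau$ to

$$(\tilde x,\,Rt_\sigma,\,Rt_\tau)\in Y_e,$$

where $\tilde x$ is its lift to $\tilde e$. If $x$ is supported at a single vertex, its $t$-coordinate there is $1$ and $|o\tilde x|\le1+\|x\|\le R$. Its image then lies in the gate at that vertex and does not depend on $e$.

By (10) and (11), the squared distances of near pairs are given by $D_1(f)$. The distances to $q$ are bounded independently of $f$. Hence so are the distances of far pairs. ∎

### Step 3. Correcting the far distances

**Lemma 9.** *There are a rational array $D_0$ and a positive semidefinite form $Q_2$ on $E$ such that:*

- *$D_0(x,y)=Q_2(x-y)$ for all near pairs, including those containing $q=0$;*
- *$D_0-J\in\mathcal C_n^-$ for every array $J$ supported on far pairs with entries in $[0,M]$.*

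*Proof.* Let $\mathcal W$ be the linear space of arrays that agree on near pairs with $Q(x-y)$ for some quadratic form $Q$ on $E$. It is defined over $\mathbb Q$. Let $\mathcal K\subset\mathcal W$ consist of the arrays in $\mathcal C_n^-$ for which $Q$ can be chosen positive semidefinite. Taking products and rescaling shows that $\mathcal K$ is a convex cone.

It suffices to prove that $\mathcal K$ spans $\mathcal W$. Then $\mathcal K$ has a rational interior point in $\mathcal W$, and a large integer multiple of this point serves as $D_0$.

Linear maps $E\to\mathbb R$ show that the span of $\mathcal K$ contains all arrays $Q(x-y)$. It remains to obtain the indicator of each far pair.

Since $\Gamma$ has no triangles, every far pair lies in $S_\sigma\times S_\rho$ for some distinct nonadjacent vertices $\sigma,\rho$, where $S_\sigma=\{x\in S:x_\sigma\ne0\}$. The sets $S_\sigma$ and $S_\rho$ are disjoint, and all pairs in $S_\sigma\times S_\rho$ are far.

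Choose an affine function $\lambda_0$ on $E$ that is negative on $S\cup\{0\}$. Choose it generically, so that the vectors $x_\sigma/\lambda_0(x)$, $x\in S_\sigma$, are distinct, and likewise for $\rho$. This is possible because, for $x\ne y$, the equation $\lambda_0(y)x_\sigma=\lambda_0(x)y_\sigma$ is a nontrivial linear condition on $\lambda_0$.

For $\alpha,\beta\in U^*$, put

$$\lambda(x)=\lambda_0(x)+\alpha(x_\sigma)+\beta(x_\rho).$$

Map $S\cup\{0\}$ to a tripod (three rays with a common origin), placing $x$ at distance $|\lambda(x)|$ from the origin. Use the first ray if $\lambda(x)\le0$. If $\lambda(x)>0$, use the second ray for $x\in S_\sigma$ and the third for $x\in S_\rho$.

The squared distances are $(\lambda(x)-\lambda(y))^2$, with an additional term on $S_\sigma\times S_\rho$ equal to

$$4\big(\lambda_0(x)+\alpha(x_\sigma)\big)_+\big(\lambda_0(y)+\beta(y_\rho)\big)_+.\tag{12}$$

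This array of squared distances lies in $\mathcal K$. So the array (12), extended by zero, lies in the span of $\mathcal K$.

The functions $\alpha\mapsto(\lambda_0(x)+\alpha(x_\sigma))_+$, for $x\in S_\sigma$, fail to be differentiable along distinct hyperplanes. They are therefore linearly independent. Equivalently, as $\alpha$ varies, the first factors in (12) span $\mathbb R^{S_\sigma}$. The second factors likewise span $\mathbb R^{S_\rho}$. Hence the arrays (12) span all arrays supported on $S_\sigma\times S_\rho$. ∎

### Conclusion

Define $D^-(f)=D_0+D_1(f)$. This is a rational affine map. Lemma 7, with $Q=Q_1+Q_2$, gives (a). If $f$ is admissible, Lemmas 8 and 9 give

$$D^-(f)=(D_0-J)+(D_1(f)+J)\in\mathcal C_n^-,$$

because a product of CAT(0) spaces is CAT(0). This proves (b) and completes the proof of Theorem 4. ∎

## 6. Proofs of Theorems 1–3

We use the Davis–Putnam–Robinson–Matiyasevich theorem [M]: every recursively enumerable subset of $\mathbb N^s$ has the form $\{a:\exists y\in\mathbb N^r,\ p(a,y)=0\}$ for an integer polynomial $p$. Applied to a universal recursively enumerable set, it shows that $r$ and $\deg p$ can be bounded in terms of $s$ alone.

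**Lemma 10.** *The cone $\mathcal C_n^\pm$ is the intersection of a computable decreasing sequence of closed semialgebraic sets $\mathcal C^{(j)}$ defined over $\mathbb Q$.*

*Proof.* Let $X_0=\{1,\dots,n\}$. Obtain $X_{j+1}$ from $X_j$ by adding a formal midpoint for each pair. Let $\mathcal C^{(j)}$ consist of the squared pseudometrics on $X_0$ that extend to a pseudometric on $X_j$ satisfying $(1^\pm)$, in which the formal midpoints are midpoints.

These sets are semialgebraic and computable by Tarski's quantifier elimination. They are closed because $\operatorname{diam}X_j\le2^j\operatorname{diam}X_0$. They contain $\mathcal C_n^\pm$.

Conversely, if an array lies in all of them, a diagonal argument gives such a pseudometric on $\bigcup_j X_j$. Its completion is geodesic and satisfies $(1^\pm)$. Now apply (F1). ∎

**Proof of Theorem 1.** By Lemma 10, non-embeddability is recursively enumerable.

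Choose an integer polynomial $p(c,y)$ such that $p(c,\cdot)$ has a zero in $\mathbb N^k$ exactly when the $c$th Turing machine halts. Then $f_c=p(c,\cdot)^2-1$ is nonnegative on $\mathbb N^k$ exactly when that machine does not halt. All the $f_c$ lie in one space $\mathcal P$. Rescale $f_c$ by a positive rational number so that $\|f_c\|_1\le\theta$. By Theorem 4, the rational array $D^\pm(f_c)$ lies in $\mathcal C_n^\pm$ exactly when the machine does not halt.

If this array is not a squared pseudometric, which is decidable, replace it by a fixed four-point space violating $(1^\pm)$. Otherwise clear denominators and identify points at distance zero. This reduces non-halting to embeddability. ∎

**Proof of Theorem 2.** Let $\mathcal P$ be the polynomials in one variable $X$ of degree at most two. Then $d=3$ and $\Gamma$ is a $30$-cycle. There are $18$ type I points per vertex. For each edge there are $8$ points $s_e(w)$ and at most $43$ further points of type III. Counting also $[0,v_0]_b$ and $q$, we get

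$$n\le30(18+8+43)+2=2072.$$

By Theorem 4,

$$\big\{s\ge0:\ \exists\varepsilon>0,\ D^\pm\big(\varepsilon(X-s)(X-s-1)\big)\in\mathcal C_n^\pm\big\}=\mathbb N.\tag{13}$$

A subset of $\mathbb R$ definable in an o-minimal structure is a finite union of points and intervals. So $\mathcal C_n^\pm$ is not definable in such a structure. In particular, it is not semialgebraic. Coordinate projection gives the same conclusion for every larger $n$.

For $\mathcal R_n$, it suffices to show that $D^+(f)\in\overline{\mathcal R_n}$ for admissible $f$. Indeed, $\overline{\mathcal R_n}\subset\mathcal C_n^+$, so (13) then holds for $\overline{\mathcal R_n}$, and closures of definable sets are definable.

In the construction of Section 4, replace $\ell_\sigma$ by zero beyond a large depth. This changes the distances arbitrarily little. Since $G$ is residually finite, it has a normal subgroup $G_0$ of finite index such that $T\to T/G_0$ is injective on a prescribed union of large balls about the roots. Repeat the construction with $T/G_0$, $G/G_0$ and the truncated functional. Its norm is still at most $B$. If the balls are large enough, the sets of values $\langle\tilde x,\tilde y\rangle$ and $\ell(\tilde x)$ are the same as on $T$, so the distances are too.

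Thus $D^+(f)$ is a limit of arrays from quotients $\mathbb R^L/\Phi$, with $\Phi\subset O(L)$ finite. Give the unitary group $U(L)$ a bi-invariant metric of diameter $\varepsilon$. The diagonal action of $\Phi$ on $\mathbb R^L\times U(L)$ is free, so the quotient is a complete manifold of nonnegative sectional curvature. As $\varepsilon\to0$, the distances between the images of points $(h,1)$ converge to those in $\mathbb R^L/\Phi$. ∎

**Proof of Theorem 3.** *(1) implies (2).* Let $K$ be defined by the inequalities $a_0+\sum_{i=1}^m a_i\xi_i\ge0$, where $a$ ranges over a recursively enumerable set $\Lambda\subset\mathbb Z^{m+1}$. Write $a=a^+-a^-$ with $a^\pm\in\mathbb N^{m+1}$. Choose an integer polynomial $p$ such that $a\in\Lambda$ exactly when $p(a^+,a^-,y)=0$ for some $y\in\mathbb N^r$. Choose an integer $\beta\ge1$ with $K\subset[-\beta,\beta]^m$, and put

$$f_\xi(a^+,a^-,y)=a_0+\sum_{i=1}^ma_i\xi_i+\beta\Big(\sum_{i=0}^ma_i^2\Big)p(a^+,a^-,y)^2.$$

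If $f_\xi$ is nonnegative at all natural arguments, then evaluating it at the zeros of $p$ shows that $\xi\in K$. Conversely, let $\xi\in K$. Where $p=0$, we have $f_\xi\ge0$ by the definition of $K$. Elsewhere $p^2\ge1$, and

$$\Big|a_0+\sum_{i=1}^m a_i\xi_i\Big|\le\beta\sum_{i=0}^m|a_i|\le\beta\sum_{i=0}^m a_i^2,$$

so again $f_\xi\ge0$.

Choose a rational $\varepsilon>0$ with $\|\varepsilon f_\xi\|_1\le\theta$ for all $\xi\in K$. By Theorem 4, the map $D(\xi)=D^\pm(\varepsilon f_\xi)$ satisfies (2). The degree and the number of variables of $f_\xi$ can be bounded in terms of $m$. Hence so can $n$.

*(2) implies (1).* Choose an integer $\beta$ with $K\subset[-\beta,\beta]^m$, and put

$$K_j=[-\beta,\beta]^m\cap D^{-1}(\mathcal C^{(j)}).$$

These compact sets decrease to $K$. By Tarski's decision procedure, we can enumerate all integer affine inequalities that hold on some $K_j$. Each of them holds on $K$. By compactness, the list includes every integer affine inequality that holds strictly on $K$. Since $K$ is compact and convex, the list defines $K$. ∎
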